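\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Expanding quasi-Einstein metrics with prescribed conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every metric of positive scalar curvature on $S^3$ is the conformal infinity of a complete expanding quasi-Einstein metric on $\R^4$. This holds for all $m>0$ and all non-positive values of the Kim--Kim constant, with no assumption of symmetry or smallness. It follows that the product of such a metric with any closed Einstein manifold of non-positive scalar curvature bounds a Poincar\'e--Einstein metric. These products include conformal classes of negative Yamabe type in every dimension at least five.
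\end{abstract}

\section{Introduction}
\subsection{Motivation and definitions}

The quasi-Einstein equations form a family with the Einstein equation at one end and the gradient Ricci soliton equation at the other. We study the existence of expanding solutions when no symmetry is available.

\begin{definition}
Let $0<m<\infty$. A complete metric $g$ on $M^{n+1}$ is quasi-Einstein, with potential $u$, if for some constant $\epsilon$
\begin{equation}\label{qe}
Ric(g)+Hess(u)-\frac1m\,du\otimes du+\frac{\epsilon}{2}g=0.
\end{equation}
It is non-trivial if $u$ is not constant, and expanding if $\epsilon>0$.
\end{definition}

Put $v=e^{-u/m}$. Kim and Kim \cite{KK} showed that
$$\mu=v\Delta v+(m-1)|\nabla v|^2-\frac{\epsilon}{2}v^2$$
is constant, and that $g+v^2g_F$ is Einstein whenever $(F^m,g_F)$ is Einstein with constant $\mu$. We scale expanding metrics so that $\epsilon=2N$, where $N=n+m$. We say that $(g,u)$ has \emph{conformal infinity} $(Y,h)$ if $M$ is the interior of a compact manifold with boundary $Y$, the function $1/v$ extends to a $C^2$ defining function for $Y$, and $v^{-2}g$ extends to a $C^2$ metric inducing $h$ on $Y$.

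Hall \cite{Hall} constructed expanding quasi-Einstein metrics on vector bundles over products of Fano K\"ahler--Einstein manifolds, for all $m>1$ and with both signs of $\mu$. They are analogues of the Einstein metrics of Wang and Wang \cite{WW} and of the solitons of Dancer and Wang \cite{DW}. Like the compact examples of L\"u, Page and Pope \cite{LPP}, they come from ordinary differential equations, and they realise only finite-dimensional families of metrics at infinity. It is natural to ask which metrics at infinity occur in general.

Much is known at the two ends of the family. For $m=0$ this is the filling problem for Poincar\'e--Einstein metrics. Graham and Lee \cite{GL} solved it near the round sphere. Anderson \cite{An} developed a degree theory in dimension four and stated the existence theorem for positive conformal classes on $S^3$. The compactness on which this rests was proved under additional hypotheses by Chang and Ge \cite{CG1,CG2}, and recently for the four-ball without them by Loren \cite{Lo} and by Mazurowski, Wang, Yao and Zhou \cite{MWYZ}. For $m=\infty$, Bamler and Chen \cite{BC} found an expanding soliton asymptotic to any cone of non-negative scalar curvature over $S^3$. Between the two ends, Anderson, Chru\'sciel and Delay \cite{ACD} studied the static case $m=1$, $\mu=0$, by degree theory for $n=2$ and by perturbation for larger $n$. For $n\geq3$ and $0<m<\infty$, the previous constructions known to us use either symmetry or perturbation. Our main result covers this whole range of $m$ in dimension four.

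\begin{theorem}\label{main}
Let $h$ be a smooth metric of positive scalar curvature on $S^3$. For all $m>0$ and all $\mu\leq0$ there is a non-trivial, complete, expanding quasi-Einstein metric on $\R^4$ with constant $\mu$ and conformal infinity $(S^3,h)$.
\end{theorem}

Taking warped products gives Einstein metrics in every dimension $m+4$.

\begin{corollary}\label{cor}
Let $h$ be as above and let $(F^m,g_F)$ be a closed Einstein manifold with constant $\mu\leq0$. Then $\R^4\times F$ carries a Poincar\'e--Einstein metric with conformal infinity $(S^3\times F,[h+g_F])$.
\end{corollary}

No relation between $h$ and $\mu$ is required. The scalar curvature $R_h+m\mu$ of $h+g_F$ can therefore be negative everywhere. Positivity of the Yamabe constant at infinity, which underlies the compactness results just cited, is then unavailable. We prove the following in its place. Fillings and their convergence are defined in Definition \ref{fill}.

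\begin{theorem}\label{cpt}
Let $(m_i,\mu_i,h_i)\to(m,\mu,h)$, where $m_i\geq0$, $\mu_i\leq0$, the metrics converge smoothly on $S^3$, and $R_h>0$. Any sequence of fillings of these data on the four-ball has a subsequence which converges, after diffeomorphisms fixing the boundary, to a filling of $(m,\mu,h)$.
\end{theorem}

We claim no novelty for the case $m=0$, although our proof includes it. There are two main steps in the proof of Theorem \ref{cpt}. The first rules out degeneration near infinity. It uses the eigenfunctions of Lee \cite{Lee} and Qing \cite{Qing} as coordinates, and combines a matrix inequality for them with a flux identity. The second bounds the size of the remaining compact region. This is a Riccati argument in the tradition of Witten--Yau \cite{WY} and Cai--Galloway \cite{CaG}, but the model is no longer hyperbolic space. It is a cohomogeneity one solution, of the kind known in physics as a domain wall (cf.\ \cite{MN}), and the comparison is made in a conformal metric determined by that solution. Theorem \ref{main} then follows by deforming $m$, $\mu$ and $h$ simultaneously, using the analytic continuation method of E.\ N.\ Dancer \cite{Da} and Buffoni--Toland \cite{BT}.

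\section{Proof of main theorems}
\subsection{Derivation of equations}

Let $M$ be the open four-ball, $Y=S^3$ its boundary, and $n=3$. Put $\phi=\log v$ and
$$L=\Delta+m\nabla_{\nabla\phi},\qquad Ric^m=Ric-m(\nabla^2\phi+d\phi\otimes d\phi).$$
The equations become
\begin{equation}\label{E}
Ric^m=-Ng,\qquad L\phi=N+\mu e^{-2\phi},
\end{equation}
and in this form they also make sense for $m=0$. On a complete solution, distance functions satisfy $Ld\leq N\coth d$ in the barrier sense \cite{Qian}. In particular the Omori--Yau maximum principle holds for $L$.

By \emph{data} we mean a triple $\tau=(m,\mu,h)$ with $m\geq0$, $\mu\leq0$ and $R_h>0$. Constants are uniform as $\tau$ ranges over a compact set.

We write $\gamma=(g,2\phi)$ for the unknown pair and $\kappa=(k,\varphi)$ for a variation of it, and we identify vector fields with one-forms. Define
\begin{align*}
\cE(\gamma)&=2\big(Ric^m+Ng,\ N+\mu e^{-2\phi}-L\phi\big),\qquad \cD_\gamma W=\mathcal L_W\gamma,\\
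\cB_\gamma\kappa&=-\operatorname{div}k-m\big(k(\nabla\phi)-\varphi\,d\phi\big)+\tfrac12d(\tr k+m\varphi).
\end{align*}
For integers $m\geq2$ these are the Einstein operator, the Lie derivative and the Bianchi operator of $g+v^2g_F$, with $\kappa$ representing $k+\varphi v^2g_F$. The following identities are standard in that case. They are polynomial in $m$, so they hold for all $m$:
\begin{gather}
\cB_\gamma\cE(\gamma)=0,\qquad \cS:=\cB\cD=-L+m\,d\phi\otimes d\phi-Ric^m,\label{bianchi}\\
\cP:=\cE'+\cD\cB=-L+\mathcal R.\notag
\end{gather}
Up to terms bilinear in $\cE(\gamma)$ and $\kappa$, the two components of $\mathcal R\kappa$ are
\begin{gather*}
-2\mathring Rk+m\big(d\phi\otimes k(\nabla\phi)+k(\nabla\phi)\otimes d\phi\big)+2m\varphi\nabla^2\phi,\\
2\langle\nabla^2\phi,k\rangle+2\big(m|\nabla\phi|^2-\mu e^{-2\phi}\big)\varphi.
\end{gather*}
Here $\mathring Rk=k-(\tr k)g$ when the sectional curvature is $-1$.

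Fix a collar of $Y$ with coordinate $\rho$, and extend $\rho$ to a positive function on $M$. Let $C^{j,\alpha}_s=\rho^sC^{j,\alpha}$, where H\"older norms are taken in a fixed conformally compact metric, and let $C_s^\infty=\bigcap_jC_s^{j,\alpha}$. For a vector field $W$ let $e_W$ be the map $p\mapsto\exp_pW(p)$ in that metric. Throughout, $\delta=4/3$.

Let $\gamma_\tau$ be the pair given near $Y$ by
$$g_\tau=\rho^{-2}(d\rho^2+h-\rho^2A),\qquad\phi_\tau=-\log\rho-\tfrac12a\rho^2,$$
$$J=\frac{R_h+m\mu}{2(N-1)},\qquad A=\frac{Ric_h-Jh}{N-2},\qquad a=\frac{\mu-J}{N-2},$$
and joined to a fixed pair in the interior by a fixed cut-off. Note that $\tr_hA+ma=J$. This is the Fefferman--Graham expansion \cite{FG} of $h+g_F$ to second order. Hence $\cE(\gamma_\tau)\in C^\infty_3$, first for integer $m$ and then, by rational dependence, for all $m\geq0$.

\begin{definition}\label{fill}
A \emph{filling} of $\tau$ is a solution $\gamma$ of (\ref{E}) on $M$ with $\gamma-\gamma_\tau\in C^\infty_\delta$. Fillings $\gamma_i$ of $\tau_i$ \emph{converge} to $\gamma$ if $\tau_i\to\tau$ and $\gamma_i-\gamma_{\tau_i}\to\gamma-\gamma_\tau$ in $C_\delta^\infty$. Two fillings are \emph{equivalent} if they differ by a diffeomorphism of $M$ which extends continuously to the identity on $Y$.
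\end{definition}

The linear theory follows Graham and Lee \cite{GL}.

\begin{lemma}\label{lin}
Suppose $\gamma-\gamma_\tau\in C^\infty_\delta$. Let $\mathcal A$ be $\cP$, $\cS$, or a scalar operator $-L+c$ with $c\geq0$. Let $s=\delta$, allowing also $s=0$ for $\cS$. There is a compactly supported function $\theta\geq0$ such that $\mathcal A+\theta:C^{j+2,\alpha}_s\to C^{j,\alpha}_s$ is an isomorphism for all $j$. Hence $\mathcal A$ is Fredholm of index zero. If $\gamma$ is a filling, then $\cS$ and $-L+c$ are isomorphisms.
\end{lemma}

\begin{proof}
Up to errors $O(\rho^\delta)$, the curvature is $-1$, $|d\phi|=1$ and $\nabla^2\phi=g-d\phi\otimes d\phi$. Up to such errors, the pairing of $\mathcal R\kappa$ with $\kappa$ in the form $|k|^2+m\varphi^2$ is
$$-2(|k|^2+m\varphi^2)+2(\tr k+m\varphi)^2+2m|k(\nabla\phi)-\varphi\,d\phi|^2.$$
To include $m=0$ we use the norm $|k|^2+(m+\frac1{10})\varphi^2$. The additional term is at least $-\frac{2}{10}\varphi^2-\frac3{20}|k|^2$, so $\mathcal R\geq-\frac{43}{20}-O(\rho^\delta)$. On the other hand
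$$-L\rho^s=(s(N-s)+o(1))\rho^s,\qquad\delta(N-\delta)\geq\tfrac{20}9>\tfrac{43}{20}.$$
The zeroth order term of $\cS$ is at least $N-o(1)$.

So in each case, for suitable $\theta$, the function $\rho^s$ is a uniformly strict supersolution of the scalar inequality given by Kato's inequality. The maximum principle bounds the $C^0_s$ norm, both on $M$ and for the Dirichlet problems on an exhaustion of $M$. Schauder estimates then give the isomorphism. On a filling, $\cS$ and $-L+c$ are injective by the maximum principle.
\end{proof}

\begin{lemma}\label{gauge}
Let $\bar\gamma$ and $\theta$ be as in Lemma \ref{lin} for $\cS$. If $\kappa\in C^\infty_\delta$ has small unweighted $C^5$ norm, there is a unique small $W\in C_0^{3,\alpha}$ with
$$\cB_{\bar\gamma}\big(e_W^*(\bar\gamma+\kappa)-\bar\gamma\big)+\theta W=0.$$
It satisfies $\|W\|_{C_0^{3,\alpha}}\leq C\|\kappa\|_{C^5}$, lies in $C^\infty_\delta$, and depends continuously on $\kappa$ in $C_\delta^\infty$.
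\end{lemma}

\begin{proof}
Apply the implicit function theorem with weight $0$. By the mean value theorem the equation can be written as $(\cS+\theta+\mathcal Q)W=-\cB\kappa$, where $\mathcal Q$ is a linear second order operator with small $C^{1,\alpha}$ coefficients. This operator is invertible for both weights, so $W\in C^{3,\alpha}_\delta$. The rest follows from Schauder estimates.
\end{proof}

\subsection{Behaviour at infinity}

\begin{lemma}\label{decay}
There are $\epsilon_1,r_1>0$ with the following property. Suppose $r\leq r_1$ and a filling satisfies
\begin{equation}\label{small}
\|\gamma-\gamma_\tau\|_{C^5(\{\rho\leq r\})}\leq\epsilon_1.
\end{equation}
Then it is equivalent to a filling $\gamma_\tau+\kappa$ which, on $\{\rho\leq r/100\}$, satisfies $|\kappa|\leq\frac12$ and
$$|\nabla^j\kappa|\leq C_j(\rho/r)^\delta,\qquad|\nabla^j\kappa|\leq C_j(r)\rho^{7/3}\qquad(j\geq0).$$
\end{lemma}

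\begin{proof}
Take $\theta$ as in Lemma \ref{lin} for $\gamma_\tau$, and $r_1$ so small that $\theta=0$ on $\{\rho\leq r_1\}$. Cut off $\gamma-\gamma_\tau$ between $\rho=r/2$ and $\rho=r$, apply Lemma \ref{gauge}, and pull $\gamma$ back by $e_W$. On $\{\rho\leq r/4\}$ the new difference $\kappa$ has $C^{2,\alpha}$ norm $O(\epsilon_1)$, and $\cB_{\gamma_\tau}\kappa=0$. Therefore
$$\cP_{\gamma_\tau}\kappa=-\cE(\gamma_\tau)+\mathcal Q(\kappa)$$
there, with $\mathcal Q$ at least quadratic. For a cut-off $\chi=\chi(\rho/r)$ supported in this region, Lemma \ref{lin} gives
$$\|\chi\kappa\|_{C^{2,\alpha}_\delta}\leq Cr^{-\delta}+C\epsilon_1\|\chi\kappa\|_{C^{2,\alpha}_\delta}.$$
The left side is finite, so we can absorb the last term. Schauder estimates give the first bound.

Now shrink the support of $\chi$ and let constants depend on $r$. Then $\cP(\chi\kappa)$ is bounded in $C^\infty_{\delta+1}$. Let $T$ be a vector field on $Y$, extended to the collar. Since $|T|_g=O(\rho^{-1})$, the derivative $\mathcal L_T\cP(\chi\kappa)$ is bounded in $C^\infty_\delta$. The flow of $T$ for time $t$ changes the coefficients of $\cP$ by $O(t)$ in $C_0^\infty$. Applying Lemma \ref{lin} to difference quotients bounds $\mathcal L_T(\chi\kappa)$ in $C_\delta^\infty$.

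Use the frame $\rho\partial_\rho,\rho e_a$, where $e_a$ is $h$-orthonormal. The terms of $\cP\kappa$ containing a derivative along $Y$ are now $O(\rho^{\delta+1})$, so
$$\big(-(\rho\partial_\rho)^2+N\rho\partial_\rho+\mathcal I\big)\kappa=O(\rho^{7/3}).$$
The constant matrix $\mathcal I$ multiplies $k_{00}$ by $2N$ and $k_{0a}$ by $N+1$. It sends $(k_{ab},\varphi)$ to $2(\sum_ck_{cc}+m\varphi)(\delta_{ab},1)$. Thus it is diagonalisable with eigenvalues $0$, $N+1$ and $2N$. As $7/3<N$, the function $\rho^{7/3}$ is a barrier for each of the resulting scalar equations. So $\kappa=O(\rho^{7/3})$, and Schauder estimates bound the derivatives.
\end{proof}

Every filling satisfies (\ref{small}) for some $r$. We may therefore assume that $\gamma-\gamma_\tau\in C^\infty_{7/3}$, and we do so until the end of Section \ref{wall}. For a function $U$ put
$$G(U)=|\nabla U|^2-U^2.$$

\begin{lemma}\label{eig}
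For $\xi\in C^\infty(Y)$ there is a unique solution of $LU_\xi=(N+1)U_\xi$ with $U_\xi-\xi/\rho\to0$ at $Y$. It satisfies $LG(U_\xi)\geq0$ and
\begin{equation}\label{Gbound}
G(U_\xi)\leq\max_Y\Big(|\nabla\xi|_h^2-\frac2N\xi\Delta_h\xi-\frac{2J}N\xi^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Expanding $L$ and using Lemma \ref{lin}, we obtain
$$U_\xi=\frac{\xi}{\rho}+\frac{\Delta_h\xi+J\xi}{2N}\rho+O(\rho^{4/3}),$$
with the remainder in $C^\infty_\delta$. So $G(U_\xi)$ extends continuously to $Y$, with boundary value the bracket in (\ref{Gbound}). For any solution of $LU=(N+1)U$, Bochner's formula and (\ref{E}) give
$$\tfrac12LG(U)=|\nabla^2U-Ug|^2+m\big(\langle\nabla\phi,\nabla U\rangle-U\big)^2.$$
The maximum principle proves (\ref{Gbound}) and uniqueness.
\end{proof}

Let $V$ be the eigenfunction with $\xi=1$. It is positive, and $|\nabla V|^2\leq V^2+C_0$ by (\ref{Gbound}). The maximum principle gives $\min\xi\leq U_\xi/V\leq\max\xi$.

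\begin{lemma}\label{pot}
On every filling, $v^2>-\mu/N$, and $v$ has no local maximum. Moreover, there are uniform constants $c,K>0$ with
$$v\geq c,\qquad\phi\geq\log V-K/V.$$
\end{lemma}

\begin{proof}
At a minimum of $\phi$ the second equation in (\ref{E}) gives $v^2\geq-\mu/N$. The inequality is strict by the strong maximum principle. So $0<L\phi\leq N$, which excludes local maxima.

If $m|\mu|\geq\frac12\min R_h$, this already gives $v\geq c$. Otherwise $J$ is uniformly positive, and (\ref{Gbound}) gives $V^2-|\nabla V|^2\geq c^2$. In general
$$L(\log V-\phi)\geq1-|\nabla V|^2/V^2,$$
and $\log V-\phi\to0$ at $Y$. Hence $v\geq V\geq c$ in this case as well.

Finally, where $V^2\geq2C_0$ we have $LV^{-1}\leq-V^{-1}$ and $L(\log V-\phi)\geq-C_0V^{-2}$. For large $K$ the function $\log V-\phi-K/V$ is therefore $L$-subharmonic on this set. It is negative off this set because $v\geq c$, and it tends to zero at $Y$. So it is non-positive.
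\end{proof}

\subsection{The interior estimate}

The topology of the ball enters here. The exclusion of bubbles follows the approach of \cite{An,CG1,BC}.

\begin{lemma}\label{int}
Let $o$ be a point of a filling. Suppose that $\operatorname{vol}B(o,1)\geq C_1^{-1}$ and that $|\phi-\phi(o)|\leq C_1$ on $B(o,R+3)$. Then on $B(o,R)$ the injectivity radius is bounded below, and the curvature, $d\phi$ and all their derivatives are bounded, in terms of $C_1$ and $R$.
\end{lemma}

\begin{proof}
Since $\mu\leq0$, Bochner's formula gives $\frac12L|\nabla\phi|^2\geq|\nabla^2\phi|^2-N|\nabla\phi|^2$. Also $0<L\phi\leq N$. Let $\chi$ be a radial cut-off with $L\chi\geq-C$. At a maximum of $\chi^2|\nabla\phi|^2+C'(\phi-\phi(o))^2$, with $C'$ large, these inequalities bound $|\nabla\phi|$. So $|\nabla\phi|\leq C$ on $B(o,R+2)$.

The metric $\tilde g=e^{m(\phi-\phi(o))}g$ satisfies
$$\widetilde{Ric}=\Big(m+\frac{m^2}2\Big)d\phi\otimes d\phi-\Big(N+\frac m2L\phi\Big)g,\qquad\tilde\Delta\phi=e^{-m(\phi-\phi(o))}L\phi.$$
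It has bounded Ricci curvature, and it is non-collapsed by volume comparison. In harmonic coordinates these equations form an elliptic system, so it suffices to bound the curvature of $\tilde g$.

If this fails, point picking and rescaling give a complete, non-flat, Ricci-flat four-manifold $Z$ of Euclidean volume growth, whose compact subsets embed in $M\subset S^4$. By \cite{CN} it has square-integrable curvature. By \cite{BKN} it is asymptotic to $\R^4/\Gamma$ for a finite group $\Gamma$ acting freely on $S^3$, and $\Gamma\neq1$ by Bishop's theorem.

Crisp and Hillman \cite{CH} showed that if $S^3/\Gamma$ embeds in $S^4$ and $\Gamma\neq1$, then $\Gamma$ is the quaternion group of order eight or the binary icosahedral group. Orient $Z$ so that $\Gamma\subset SU(2)$. The Mayer--Vietoris sequence shows that $Z$ is rationally acyclic, so its Euler characteristic is $e=1$ and its signature is $\sigma=0$.

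For a Ricci-flat space asymptotic to $\R^4/\Gamma$, the Gauss--Bonnet and signature formulae read
$$\frac1{2\pi^2}\int|W^\pm|^2=2e\pm3\sigma-c_\pm,\qquad c_++c_-=\frac4{|\Gamma|},$$
where $c_\pm$ depend only on $\Gamma$. Kronheimer's space \cite{Kr} has $W^+=0$, $e=b+1$ and $\sigma=-b$, with $b=4$ or $8$ for our two groups. Hence $c_-=b-2+4/|\Gamma|>2$. This makes $\int_Z|W^-|^2$ negative, a contradiction.
\end{proof}

\subsection{A collar of definite size}

Let $r(\gamma)$ be the supremum of those $r\leq r_1$ for which some filling equivalent to $\gamma$ satisfies (\ref{small}). This plays the role of the harmonic radius in \cite{An90}.

\begin{proposition}\label{collar}
There is a uniform constant $r_0>0$ with $r(\gamma)\geq r_0$ for every filling.
\end{proposition}

\begin{proof}
Suppose that $r_i=r(\gamma_i)\to0$ and $\tau_i\to\tau$. Use the representatives given by Lemma \ref{decay} with $r=r_i/2$. Put $s_i=r_i/200$ and $\varrho=\rho/s_i$. In Steps 1--3 we replace $\phi_i$ by $\phi_i+\log s_i$, which replaces $\mu_i$ by $s_i^2\mu_i\to0$.

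Choose arbitrary points $y_i\in Y$, and let $s_iy$ be $h_i$-normal coordinates at $y_i$. A subsequence converges on $\R^n\times(0,1)$ to a solution with $\mu=0$ and
\begin{equation}\label{asym}
g=\varrho^{-2}(d\varrho^2+dy^2)+O(\varrho^\delta),\qquad\phi=-\log\varrho+O(\varrho^\delta).
\end{equation}
These estimates hold with all covariant derivatives, uniformly in $y$.

\smallskip\noindent\emph{Step 1: a complete limit.}
Put $U_0=s_iV$. By Lemmas \ref{eig} and \ref{pot},
\begin{equation}\label{low}
|\nabla U_0|\leq U_0+Cs_i,\qquad\phi_i\geq\log U_0-Ks_i/U_0.
\end{equation}
Since $\phi_i$ has no local maximum, $\phi_i$ and hence $U_0$ are bounded above outside any fixed collar $\{\varrho\leq\varrho_1\}$. For small $\varrho$,
$$|(L-N-1)\varrho^{-1}|\leq C\varrho^{\delta-1},\qquad(L-N-1)\varrho^{\delta-1}\leq-\varrho^{\delta-1}.$$
So $\varrho^{-1}\pm C\varrho^{\delta-1}$ are barriers for $U_0$, and for some fixed $\varrho_1>0$ we have
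$$U_0=\varrho^{-1}(1+O(\varrho^\delta))\geq\tfrac12\varrho^{-1}\quad\text{on }\{\varrho\leq\varrho_1\}.$$
Treating this collar and its complement separately, we find that
\begin{equation}\label{up}
\phi_i-\log U_0\leq C/U_0\quad\text{on all of }M.
\end{equation}

Let $o_i$ be the point $y=0$, $\varrho=\varrho_1$. By (\ref{low}) and (\ref{up}), $\log U_0$ and $\phi_i$ are bounded on balls of fixed radius about $o_i$. Lemma \ref{int} gives a smooth, complete, pointed limit $(M_\infty,g,\phi)$ containing the collar (\ref{asym}). On it the function $t=\log U_0$ satisfies
\begin{equation}\label{phit}
0\leq\phi-t\leq Ce^{-t}.
\end{equation}

\smallskip\noindent\emph{Step 2: coordinates.}
Write $\bar y=s_iy$. Choose logarithmic cut-offs $\chi_i(|\bar y|)\in[0,1]$, equal to $1$ for $|\bar y|\leq s_i^{1/2}$ and to $0$ for $|\bar y|\geq s_i^{1/4}$, such that
$$|\bar y||\chi_i'|+|\bar y|^2|\chi_i''|\leq C/|\log s_i|.$$
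For $1\leq a\leq n$ let $U_a$ be the eigenfunction with boundary data $\bar y^a\chi_i$. For $c=(c_0,c')\in\R\times\R^n$ put $U_c=c_0U_0+\sum c_aU_a$. Its boundary data $\xi$ satisfy $|\nabla\xi|^2\leq|c'|^2+o(1)|c|^2$ and $|\xi\Delta\xi|+\xi^2=o(1)|c|^2$. By (\ref{Gbound}),
\begin{equation}\label{matrix}
G(U_c)\leq|c'|^2+o(1)|c|^2\quad\text{on }M.
\end{equation}

Put $x^a=U_a/U_0$. Choosing $c_0$ so that $U_c$ vanishes at a given point shows that $U_0|\nabla x^a|\leq1+o(1)$ wherever $x$ is bounded. The boundary value of $x$ is $y$ on bounded sets of $y$. Integrating from the boundary gives $|x-y|\leq C\varrho$ on such sets, for $\varrho\leq\varrho_1$ and large $i$. Also $|\nabla U_a|^2\leq U_a^2+2$. So the $U_a$ converge on $M_\infty$ along a subsequence, and there $G(U_c)\leq|c'|^2$.

Let $L_1=L+2\nabla_{\nabla t}$. Then $L_1x^a=0$, while in the collar
$$L_1y^a=O(\varrho^{1+\delta}),\qquad L_1\varrho^s=\big(s(s-N-2)+O(\varrho^\delta)\big)\varrho^s.$$
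The maximum principle on a thin slab improves $x-y=O(\varrho)$ to $x-y=O(\varrho^{1+\delta})$, and Schauder estimates apply to the derivatives. Hence $(x,t)$ are coordinates on a part $\R^n\times[t_0,\infty)$ of the collar.

\smallskip\noindent\emph{Step 3: the limit is hyperbolic.}
Let $\mathbf G$ be the Gram matrix of $dt,e^tdx^1,\dots,e^tdx^n$. At any point,
$$dU_c=U_c\,dt+e^tc'\cdot dx,$$
and the value of $U_c$ there can be prescribed by the choice of $c_0$. So the inequalities $G(U_c)\leq|c'|^2$ say exactly that
$$I-\mathbf G=\begin{pmatrix}P&b^T\\ b&S\end{pmatrix}\geq0.$$
The entries of this matrix are $O(e^{-\delta t})$ in the collar, and $|b|\leq\frac12(P+\tr S)$.

Write $e^{m\phi}d\mathrm{vol}=\omega\,e^{Nt}dx\,dt$ in the collar. By (\ref{phit}),
\begin{equation}\label{dens}
\omega=e^{m(\phi-t)}(\det\mathbf G)^{-1/2}\geq1+\tfrac12(P+\tr S),
\end{equation}
and $\omega=1+O(e^{-t})$. The equation for $U_0$ is $Lt=N+P$, which in these coordinates is the flux identity
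\begin{equation}\label{flux}
\partial_t\big(\omega(1-P)\big)=(N+1)\omega P+e^{-t}\partial_a(\omega b^a).
\end{equation}

Let $\eta(x)=\exp(-\sqrt{1+|x|^2})$, so that $|\partial\eta|\leq\eta$. Put
$$\bar P(t)=\int\eta P\,dx,\quad\bar S(t)=\int\eta\tr S\,dx,\quad I_P(t)=\int_t^\infty\bar P,\quad I_S(t)=\int_t^\infty\bar S.$$
By (\ref{dens}), $1-\omega(1-P)\leq\frac12(1+Ce^{-t})P-\frac12\tr S$. Multiplying (\ref{flux}) by $\eta$ and integrating over $\R^n\times[t,\infty)$ therefore gives
\begin{equation}\label{ineq}
(N+1)I_P+\tfrac12\bar S\leq\tfrac12(1+Ce^{-t})\bar P+Ce^{-t}(I_P+I_S).
\end{equation}
For large $t$ we may discard both terms in $I_P$ and integrate once more. This gives $I_S\leq2I_P$. Substituting back into (\ref{ineq}),
$$(N+1-Ce^{-t})I_P\leq-\tfrac12(1+Ce^{-t})I_P',$$
and so
\begin{equation}\label{fast}
I_P=O(e^{-(2N+1)t}).
\end{equation}

On the other hand, $e^{2t}P=-G(U_0)$ is non-negative and $L$-superharmonic on $M_\infty$. Suppose it is not identically zero, so that it is positive. If $d$ is the distance from the base point, then $\int_d^\infty\sinh^{-N}$ is $L$-subharmonic away from that point and tends to zero at infinity. So a positive multiple of it lies below $e^{2t}P$ on $\{d\geq1\}$. Since $d\leq t+C$ on the part of the collar where $|x|\leq1$, we get $\bar P\geq ce^{-(N+2)t}$. This contradicts (\ref{fast}).

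Thus $P=0$, and then $I_S\leq2I_P$ gives $\mathbf G=I$ for large $t$ in the collar. The non-negative superharmonic functions $|c'|^2-G(U_c)$ vanish on an open set, and hence everywhere. So $(x,e^{-t})$ is a local isometry from the complete manifold $M_\infty$ to the upper half-space, and it is therefore an isometry.

Finally $L(\phi-t)=0$ and $Le^{-t}=-(N-1)e^{-t}$. The Omori--Yau principle, applied to the bounded function $e^t(\phi-t)$, gives $\phi=t$.

\smallskip\noindent\emph{Step 4: enlarging the collar.}
Fix an embedding $\iota$ of $Y$ in Euclidean space, with nearest point projection $\pi$. Put $\mathbf x_i=U_\iota/V$, which is bounded. Applying (\ref{Gbound}) to the components of $\iota$ minus bounded constants gives $|\nabla\mathbf x_i|\leq C/V$ on $M$.

So $(\mathbf x_i-\iota(y_i))/s_i$ subconverges on $M_\infty$ to a solution $\mathbf x$ of $L_1\mathbf x=0$. It is Lipschitz for the Euclidean metric of the half-space, and its boundary value is the linear map $d\iota$. Thus $|\mathbf x-d\iota(x)|\leq Ce^{-t}$. Since $L_1e^{-t}=-(N+1)e^{-t}$, the Omori--Yau principle gives $\mathbf x=d\iota(x)$. In the rescaled coordinates, therefore, the maps
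$$\Phi_i=(\pi\circ\mathbf x_i,\,1/V),$$
with values in $Y\times(0,\infty)$, converge smoothly to the isometry $(x,e^{-t})$.

The points $y_i$ were arbitrary. So for each fixed $R$, and large $i$, the map $\Phi_i$ is defined on the whole $R$-neighbourhood of $\{\varrho=\varrho_1\}$, and $\Phi_i^*\gamma_{\tau_i}-\gamma_i\to0$ in $C^5$ there. For small fixed $\lambda$, Step 2 shows that $\Phi_i$ is within $C\lambda^\delta+o(1)$ of the identity in $C^6$ on $\{\lambda\leq\varrho\leq2\lambda\}$. Interpolate on this region, and use the identity on $\{\varrho\leq\lambda\}$. The result is a local diffeomorphism which carries $\gamma_i$ to within $C\lambda^\delta+o(1)$ of $\gamma_{\tau_i}$ in $C^5$.

The segments $\{y\}\times[\lambda s_i,3r_i]$ have length bounded in terms of $\lambda$, so they lift through this map if $R$ is large. The lifts define a right inverse on $Y\times(0,3r_i)$, which is an embedding into $M$ equal to the identity near $Y$. By uniqueness of collars, its restriction to $\{\rho\leq2r_i\}$ extends to a diffeomorphism of $M$. Taking $\lambda$ small and then $i$ large, we obtain $r(\gamma_i)\geq2r_i$. This is a contradiction.
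\end{proof}

\subsection{Comparison with a cohomogeneity one solution}\label{wall}

Put $\zeta=-\mu e^{-2\phi}/N$. On a filling, $0\leq\zeta<1$ and $L\phi=N(1-\zeta)$. Consider the metric $dt^2+f(t)^2dx^2$ on $\R\times\R^n$, with $\phi=\phi(t)$. In terms of $\ell=\dot f/f$, $p=\dot\phi$ and $\Theta=n\ell+mp$, the equations (\ref{E}) are
\begin{gather}
\dot\ell=N-\ell\Theta,\qquad\dot p=N(1-\zeta)-p\Theta,\qquad\dot\zeta=-2p\zeta,\label{ode}\\
\Theta^2-n\ell^2-mp^2=N(N-1-m\zeta).\label{con}
\end{gather}
The constraint (\ref{con}) is preserved by (\ref{ode}). With $z=p/\ell$, it determines $\ell$ as a smooth positive function on the triangle $\zeta\geq0$, $z\geq0$, $\zeta+z\leq1$. The system reduces to
$$\dot\zeta=-2\ell z\zeta,\qquad\dot z=\frac N\ell(1-\zeta-z).$$

The triangle is forward invariant. The vertex $(\zeta,z)=(1,0)$ is a saddle, and one branch of its unstable manifold enters the interior. Along this branch $\zeta$ decreases and $z$ increases, so it tends to the vertex $(0,1)$. That vertex is a sink with eigenvalues $-2$ and $-N$. Since $N\geq3$, we have $1-z=O(\zeta)$ along the branch, locally uniformly in $m$. Linearising (\ref{con}) then gives
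\begin{equation}\label{wallexp}
\ell,\,p=1+O(\zeta),\qquad\Theta=N-\frac{mN\zeta}{2(N-1)}+O(\zeta^2).
\end{equation}

If $\mu<0$, this orbit defines $\ell$ and $p$ as functions of $\phi$ on the range $0<\zeta<1$. If $\mu=0$ we put $\ell=p=1$. Define further functions of $\phi$ by
$$\Lambda=\Theta-\ell,\qquad\beta=\frac{m(\ell-p)}{\Lambda}=\frac{m(1-z)}{n-1+mz},\qquad\Psi=\Theta+\beta p.$$
A prime will denote $d/d\phi$. Since $z$ increases,
\begin{equation}\label{beta}
0\leq\beta\leq\frac m{n-1},\qquad\beta'\leq0.
\end{equation}
Substitution in (\ref{ode}) and (\ref{con}) gives
$$\Lambda'=\beta\Lambda,\qquad\Lambda\Psi=N(N-1-m\zeta),\qquad p\beta'=\frac{mN\zeta}{\Lambda}-\beta\Psi.$$
Differentiating the second identity and using the other two, we obtain
\begin{equation}\label{key}
\Psi'-2p\beta'=\beta\Psi.
\end{equation}

For a hypersurface in a filling, with unit normal $\nu$ and mean curvature $H=\operatorname{div}\nu$, put $q=\partial_\nu\phi$ and
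$$D=H+(m+\beta)q-\Psi=(H-n\ell)+(m+\beta)(q-p).$$

\begin{proposition}\label{depth}
Let $\Omega$ be a compact domain in a filling, with smooth boundary. Suppose that $D\geq D_0>0$ on $\partial\Omega$, for the outward normal. Then every point of $\Omega$ lies within distance $4N/D_0$ of $\partial\Omega$.
\end{proposition}

\begin{proof}
Join the point to $\partial\Omega$ by a shortest geodesic of the metric $\Lambda(\phi)^2g$. Along its interior, the hypersurfaces $\Sigma$ equidistant from $\partial\Omega$ in this metric are smooth. They move with normal speed $1/\Lambda$ with respect to $g$. Let a dot denote the derivative by outward $g$-arclength along the geodesic, let $II$ be the second fundamental form, and put $T=|\nabla^\Sigma\phi|^2$. The first variation formulae give
$$\dot H=\beta\Delta_\Sigma\phi-(\beta^2-\beta')T-|II|^2-Ric(\nu,\nu),\qquad\dot q=\nabla^2\phi(\nu,\nu)+\beta T.$$
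From (\ref{E}),
\begin{align*}
Ric(\nu,\nu)&=-N+m\nabla^2\phi(\nu,\nu)+mq^2,\\
\Delta_\Sigma\phi&=N(1-\zeta)-m(q^2+T)-\nabla^2\phi(\nu,\nu)-Hq.
\end{align*}
In $\dot D$ the Hessian terms cancel, and the terms in $T$ add up to $\beta'T\leq0$. With $B=m+m\beta-\beta'$ we obtain
\begin{equation}\label{ric}
\dot D\leq N+\beta N(1-\zeta)-\frac{H^2}n-\beta Hq-Bq^2-\Psi'q.
\end{equation}

The level sets of the model solution give equality in (\ref{ric}), with $D\equiv0$. So the right side vanishes at $(H,q)=(n\ell,p)$. Expand it in $\hat H=H-n\ell$ and $\hat q=q-p$. The coefficient of $\hat H$ is $-(2\ell+\beta p)$. The coefficient of $\hat q$ is $-(n\beta\ell+2Bp+\Psi')$, which equals $-(m+\beta)(2\ell+\beta p)$ by (\ref{key}) and the definition of $\beta$. Hence
$$\dot D\leq-(2\ell+\beta p)D-\Big(\frac{\hat H^2}n+\beta\hat H\hat q+B\hat q^2\Big).$$

By (\ref{beta}), the last bracket is at least $\hat H^2/(2n)+m\hat q^2$. By the Cauchy--Schwarz inequality and $m+\beta\leq2m$, this is at least $D^2/(4N)$. So $\dot D\leq-D^2/(4N)$ while $D$ is positive. Moving inwards, $1/D$ decreases at rate at least $1/(4N)$. The geodesic therefore has $g$-length at most $4N/D_0$.
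\end{proof}

\begin{proof}[Proof of Theorem \ref{cpt}]
By Proposition \ref{collar} and Lemma \ref{decay}, we may assume that $\gamma_i-\gamma_{\tau_i}$ is bounded in $C^\infty_{7/3}$ on a fixed collar. On the level sets of $\rho$ we then have, uniformly in $i$,
$$H+mq=N+J\rho^2+O(\rho^{7/3}),\qquad q=1+O(\rho^2),\qquad N\zeta=-\mu\rho^2+O(\rho^4).$$
By (\ref{wallexp}), $\beta(q-p)=O(\rho^4)$, and the term $m\mu$ in $J$ cancels against the corresponding term in $\Theta$. This leaves
$$D=\frac{R_h}{2(N-1)}\rho^2+O(\rho^{7/3}).$$
So $D$ is uniformly positive on some fixed hypersurface $\{\rho=\rho_0\}$.

By Proposition \ref{depth}, the regions $\{\rho\geq\rho_0\}$ have uniformly bounded diameter. On them $c\leq v\leq C$ by Lemma \ref{pot}, so Lemma \ref{int} applies with a base point in the collar. Cheeger--Gromov compactness gives a subsequence which converges smoothly on compact sets after diffeomorphisms. We may take these to be the identity on the collar, where the pairs already subconverge in the given coordinates. Since $7/3>\delta$, the convergence holds in $C^\infty_\delta$.
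\end{proof}

\subsection{Existence}

We first control equivalences.

\begin{lemma}\label{proper}
Near $Y$, every equivalence has the form $e_W$ with $W\in C^\infty_\delta$. Suppose $\gamma_i\to\gamma$ and $\gamma_i'\to\gamma'$ are fillings, and $F_i^*\gamma_i'=\gamma_i$ for equivalences $F_i$. Then $\gamma$ and $\gamma'$ are equivalent. If $\gamma=\gamma'$, then $F_i=e_{W_i}$ for large $i$, with $W_i\to0$ in $C_0^\infty$.
\end{lemma}

\begin{proof}
In coordinates on the closed collar, the vector field $-e^\phi\nabla\phi/|\nabla\phi|^2$ equals $\partial_\rho+O(\rho^\delta)$ and is $C^1$ up to $Y$. Its integral curve from $y\in Y$ is, at time $s$, within $g$-distance $O(s^\delta)$ of $(y,s)$. An equivalence $F$ matches these curves for the two fillings, so it moves points by $O(\rho^\delta)$. The transformation law for the Christoffel symbols under the isometry $F$, together with interpolation, gives the same bound for all derivatives of $W$.

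These bounds are uniform along convergent sequences. By the Arzel\`a--Ascoli theorem, the isometries $F_i$ subconverge locally smoothly to an equivalence. If $\gamma=\gamma'$, the limit fixes each integral curve pointwise, so it is the identity. The last claim follows.
\end{proof}

Fix data $(m,\mu,h)$. Marques \cite{Ma} proved that the space of metrics of positive scalar curvature on $S^3$ is path-connected. By polynomial approximation there is a path $h_t$ of such metrics, polynomial in $t$, with $h_0$ the unit round metric and $h_1=h$. Put
$$\tau_t=(mt^2,\mu t^2,h_t),$$
for $t$ in an open interval containing $[0,1]$.

Let $\mathcal M$ be the space of pairs $(t,[\gamma])$, where $[\gamma]$ is an equivalence class of fillings of $\tau_t$, with the quotient topology. By Lemma \ref{proper}, each equivalence acts continuously on fillings, the quotient map is open, and $\mathcal M$ is Hausdorff. By Theorem \ref{cpt}, the part of $\mathcal M$ over $[0,1]$ is compact. Call a filling \emph{non-degenerate} if $\ker\cE'=\operatorname{im}\cD$ in $C^\infty_\delta$. This depends only on its equivalence class.

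\begin{lemma}\label{chart}
Each point of $\mathcal M$ has a neighbourhood homeomorphic, preserving $t$, to the zero set of a real analytic map $\mathbf f(t,w)$ from an open subset of $\R\times\R^d$ to $\R^d$, for some $d\geq0$. The non-degenerate points are those where $\partial_w\mathbf f$ is invertible.
\end{lemma}

\begin{proof}
Let the point be $(t_0,[\gamma_0])$, and put $\bar\gamma_t=\gamma_0+\gamma_{\tau_t}-\gamma_{\tau_{t_0}}$. Consider
$$\mathcal F(t,\kappa)=\cE(\bar\gamma_t+\kappa)+\cD_{\bar\gamma_t+\kappa}\cB_{\bar\gamma_t}\kappa,$$
where the operators are formed with the data $\tau_t$. This maps a neighbourhood of $(t_0,0)$ in $\R\times C^{2,\alpha}_\delta$ to $C^{0,\alpha}_\delta$. It is analytic, since the same formula defines a bounded holomorphic map on a complex neighbourhood. Its $\kappa$-derivative at $(t_0,0)$ is $\cP$, which is Fredholm of index zero. By elliptic regularity its zeros lie in $C^\infty_\delta$, and the two topologies agree on them.

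At a zero, (\ref{bianchi}) shows that $W=\cB_{\bar\gamma_t}\kappa$ satisfies $\cS_\gamma W=0$, where $\gamma=\bar\gamma_t+\kappa$. Near $\gamma_0$ we have $Ric^m<0$, so $W=0$ by the maximum principle. Thus $\gamma$ is a filling.

Conversely, Lemma \ref{gauge} with $\theta=0$ moves every filling near $\gamma_0$ continuously to an equivalent zero of $\mathcal F$. If two zeros close to $(t_0,0)$ are equivalent, then by Lemma \ref{proper} the equivalence is $e_W$ with $W$ small. The uniqueness in Lemma \ref{gauge} gives $W=0$. So the zero set of $\mathcal F$ near $(t_0,0)$ is a neighbourhood in $\mathcal M$.

At a zero, the linearised Bianchi identity shows in the same way that
$$\ker\partial_\kappa\mathcal F=\ker\cE'_\gamma\cap\ker\cB_{\bar\gamma_t}.$$
Since $\cB_{\bar\gamma_t}\cD_\gamma$ is invertible, this space is isomorphic to $\ker\cE'/\operatorname{im}\cD$. Lyapunov--Schmidt reduction now gives $\mathbf f$.
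\end{proof}

\begin{lemma}\label{start}
There is exactly one point of $\mathcal M$ with $t=0$, and it is non-degenerate.
\end{lemma}

\begin{proof}
Here $m=\mu=0$, so $g$ is Einstein and $\Delta\phi=3$. The hyperbolic metric gives a filling, with $\phi$ supplied by Lemma \ref{lin}.

By Lemma \ref{decay}, any filling has a $C^2$ conformal compactification. In dimension four, such an Einstein metric with smooth conformal infinity has a smooth normal form $x^{-2}(dx^2+h_x)$, after a $C^1$ change of collar fixing $Y$ \cite{CDLS}. Qing \cite{Qing} proved that it is hyperbolic if the conformal infinity is the round $S^3$. The curvature equations then give $h_x=(1-x^2/4)^2h_0$, and $x/\rho\to1$ at $Y$.

So two fillings have isometric collars, by a map which is the identity on $Y$. This map extends to a global isometry of hyperbolic space. The two functions $\phi$ differ by a harmonic function tending to zero, and hence agree.

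Suppose that $\cP(k,\varphi)=0$ with $(k,\varphi)\in C^\infty_\delta$. Then $-\Delta|k|\leq2|k|$. If $d$ is the distance from a point, then $(\cosh d)^{-\delta}$ is a uniformly strict supersolution of this inequality, because $\delta(3-\delta)>2$. So $k=0$. Then $\varphi$ is harmonic and tends to zero, so it vanishes too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal N$ be the closure in $\mathcal M$ of the set of non-degenerate points. We claim that each point of $\mathcal N$ has a neighbourhood in $\mathcal N$ consisting of an even number of arcs issuing from that point and otherwise disjoint.

Complexify the map $\mathbf f$ of Lemma \ref{chart}. Consider the finitely many irreducible components of the germ $\{\mathbf f=0\}$ which are not contained in $\{\det\partial_w\mathbf f=0\}$. They contain all nearby non-degenerate points. By the implicit function theorem they are curves. Near the centre, they meet each other and $\{\det\partial_w\mathbf f=0\}$ at most at the centre itself.

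A curve which is not preserved by complex conjugation has no real point other than the centre. On a curve which is preserved, conjugation lifts to an antiholomorphic involution of the normalising disc. Its fixed set is a smooth arc through the origin, so this curve contributes exactly two arcs. This proves the claim.

The part of $\mathcal N$ over $[0,1]$ is compact, so it is a finite graph. All its vertices with $0<t<1$ have even valence. By Lemma \ref{start} it has exactly one point with $t=0$, and that point has valence one. A finite graph cannot have just one vertex of odd valence. Hence there is a point with $t=1$, that is, a filling of $(m,\mu,h)$.

By Lemma \ref{decay} we may assume that $\gamma-\gamma_\tau\in C^\infty_{7/3}$. Then $g$ is complete, and $\rho v$ and $v^{-2}g$ are $C^2$ up to the boundary, where they induce $1$ and $h$. The potential $u=-m\phi$ is not constant and solves (\ref{qe}).
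\end{proof}

Corollary \ref{cor} follows, because $g+v^2g_F$ is Einstein with constant $-N$, and $v^{-2}g+g_F$ is a $C^2$ compactification of it.

\section{Examples and future work}

\subsection{An example}
Let $h$ be the unit round metric and let $\mu=1-m\leq0$. One solution is hyperbolic space with $v=\cosh d$, where $d$ is the distance from a point. Theorem \ref{main} allows us to replace $h$ by any metric of positive scalar curvature.

Take $m=2$ and let $F$ be a closed surface of curvature $-1$. We obtain a Poincar\'e--Einstein metric on $\R^4\times F$ for every such $h$, and its conformal infinity has negative Yamabe type whenever $R_h<2$. A Ricci-flat K3 surface gives examples in dimension eight.

For $m=1$ and $\mu=0$, the Lorentzian metric $-v^2dt^2+g$ solves the five-dimensional vacuum equations with negative cosmological constant. So every static boundary $-dt^2+h$ on $\R\times S^3$ with $R_h>0$ bounds a static vacuum spacetime without horizons.

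\subsection{Remarks on the geometry of the metrics}
The sectional curvatures tend to $-1$ at infinity. An isometry of $g$ which preserves $u$ induces an isometry of $h$, and it is determined by that isometry, by the proof of Lemma \ref{proper}. So if $h$ has no symmetries, neither has $(g,u)$.

The proof of Proposition \ref{depth} works in every dimension, and its hypothesis cannot be weakened to $D\geq0$ with a uniform conclusion. The quotient of the model solution by a lattice in $\R^n$ has flat conformal infinity, level sets with $D=0$, and a cusp of infinite depth.

\subsection{Future families}
We have not treated $\mu>0$. Our lower bound for $v$ uses the sign of $\mu$, and for positive $\mu$ the Ricci-flat warped products of B\"ohm \cite{Bo} are possible bubbles. Understanding this degeneration might produce steady quasi-Einstein metrics without symmetry. It would also be interesting to make our estimates uniform as $m\to\infty$, and so to obtain the solitons of \cite{BC} as limits. Finally, the examples of \cite{Hall} suggest replacing the ball by a disc bundle over a surface, where the topological argument of Lemma \ref{int} no longer applies.

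\end{document}
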